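\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\newtheorem{alphproblem}[alphthm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\ip{\langle}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Dreg}{\mathcal D_{\rm reg}}
\newcommand{\FF}{\mathbb F}
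\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[On automorphisms, quasi-cocycles and strong freeness]{On automorphisms, quasi-cocycles, and strong asymptotic freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countable non-amenable group with no non-trivial finite normal subgroups and with an unbounded quasi-cocycle into $\ell^2(G)$. Given countably many automorphisms that are distinct in $\Out(G)$, we find a sequence in $G$ whose images under these automorphisms become free from each other and from $G$ in operator norm. It follows that $\Aut(G)$ satisfies no mixed identity. The result applies to acylindrically hyperbolic groups and to groups with positive first $\ell^2$-Betti number, including torsion groups. It rests on an isoperimetric characterization of strong convergence with operator coefficients, valid for all countable groups.
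\end{abstract}

\maketitle

\section{Introduction}
This paper asks how independent an element of a group can be from its images under automorphisms, when independence is measured by norms in the regular representation.

Let $H$ be a group and $B$ a $C^*$-algebra. We write $B[H]$ for the algebra of finite sums $p=\sum_w c_w\otimes w$ with $c_w\in B$ and $w\in H$, and $\norm p$ for the norm in $B\otimes_{\min}C^*_r(H)$. A sequence of homomorphisms $\pi_n\colon H\to G$ \emph{converges strongly} if
\[
\norm{\pi_n(p)}\longrightarrow\norm p
\]
for every $p\in\mathbb C[H]$. It \emph{converges completely} if the same holds for every $B$ and every $p\in B[H]$. Taking $p=1-w$ shows that a strongly convergent sequence is \emph{eventually faithful}: if $w\neq1$, then $\pi_n(w)\ne1$ for all large $n$.

For $\Phi\subseteq\Aut(G)$, let $\FF(\Phi)$ be the free group on symbols $z_\phi$, $\phi\in\Phi$. Each $t\in G$ defines a retraction
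\[
\pi_t\colon G*\FF(\Phi)\to G,\qquad z_\phi\mapsto\phi(t).
\]

\begin{alphproblem}\label{prob:main}
For which $G$ and $\Phi$ is there a sequence $(t_n)$ in $G$ such that the retractions $\pi_{t_n}$ converge strongly?
\end{alphproblem}

The case $\Phi=\{\id\}$ is central to recent work on reduced group $C^*$-algebras. Building on Louder--Magee \cite{LM}, Amrutam, Gao, Kunnawalkam Elayavalli and Patchell \cite{AGKEP} found such sequences in finitely generated acylindrically hyperbolic groups with rapid decay and trivial finite radical. Ozawa \cite[Theorem 1]{Ozawa} found them in all infinite countable groups with a topologically free extreme boundary; see also \cite{Yang,AKP}. A group with such a boundary contains non-abelian free subgroups. For $\mathrm{II}_1$ factors, with the trace in place of the norm, the corresponding statement is Popa's free independence theorem \cite{Popa}. As for automorphisms, Antol\'in, Minasyan and Sisto \cite{AMS} showed that a non-inner automorphism of an acylindrically hyperbolic group with trivial finite radical sends some element to a non-commensurable one.

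We solve Problem~\ref{prob:main}, for all countable $\Phi$, under a cohomological hypothesis on $G$. Let $\lambda$ be the left regular representation. A map $q\colon G\to\ell^2(G)$ is a \emph{quasi-cocycle} if
\[
D(q)\coloneqq\sup_{g,h\in G}\norm{q(gh)-q(g)-\lambda(g)q(h)}<\infty .
\]
Thom's class $\Dreg$ consists of the countable non-amenable groups that admit an unbounded quasi-cocycle into $\ell^2(G)$ \cite[Section 2]{Thom}.

\begin{alphthm}\label{thm:main}
Let $G\in\Dreg$ have no non-trivial finite normal subgroups, and let $\Phi\subseteq\Aut(G)$ be countable and non-empty. The following are equivalent:
\begin{itemize}
\item[(i)] the elements of $\Phi$ have distinct images in $\Out(G)$;
\item[(ii)] $(\pi_{t_n})$ is eventually faithful for some sequence $(t_n)$ in $G$;
\item[(iii)] $(\pi_{t_n})$ converges completely for some sequence $(t_n)$ in $G$.
\end{itemize}
\end{alphthm}

The class $\Dreg$ contains all countable acylindrically hyperbolic groups \cite{HO13} and all countable groups with positive first $\ell^2$-Betti number \cite{Thom}. The latter include finitely generated torsion groups \cite{Osin} and simple groups \cite{OT}. So Theorem~\ref{thm:main} applies in situations where no ping-pong argument is available.

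A \emph{mixed identity} of a group $\Lambda$ is a non-trivial element of $\Lambda*\ip z$ that is killed by every retraction onto $\Lambda$. Hull and Osin \cite{HO16} proved that acylindrically hyperbolic groups with trivial finite radical have no mixed identities. Theorem~\ref{thm:main} extends this to $\Dreg$ and allows the constants to be automorphisms. We identify $G$ with $\Inn(G)$.

\begin{alphcor}\label{cor:mif}
Let $G$ be as in Theorem~\ref{thm:main} and let $G\le\Lambda\le\Aut(G)$. Then $\Lambda$ has no mixed identities. More precisely, each non-trivial element of $\Lambda*\ip z$ survives some substitution $z\mapsto t$ with $t\in G$.
\end{alphcor}

For certain acylindrically hyperbolic groups $G$, the first assertion follows from \cite{HO16} because $\Aut(G)$ is itself acylindrically hyperbolic; see \cite{GH}. No such information about $\Aut(G)$ is needed here. If the quotient is exact, the corollary also holds at the level of norms.

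\begin{alphcor}\label{cor:exact}
In Corollary~\ref{cor:mif}, suppose that $\Lambda/G$ is countable and exact. Then there are $t_n\in G$ such that the retractions $\Lambda*\ip z\to\Lambda$, $z\mapsto t_n$, converge completely.
\end{alphcor}

\begin{remark}
By \cite[Theorems 2.6 and 3.1]{Robert}, the conclusion of Corollary~\ref{cor:exact} implies that $C^*_r(\Lambda)$ is selfless, and hence has stable rank one and strict comparison. The conclusion is strictly stronger than selflessness. Indeed, $\FF_2\times\FF_2$ \cite{Ozawa} and free Burnside groups of large odd exponent \cite{Cascioli} have selfless reduced $C^*$-algebras, but they satisfy mixed identities.
\end{remark}

The link between quasi-cocycles and operator norms is an isoperimetric inequality. For $\mathbf t=(t_1,\dots,t_r)\in G^r$ and a finite set $A\subseteq G$, put
\[
e_{\mathbf t}(A)\coloneqq\#\{(x,i)\mid x\in A,\ xt_i\in A\}.
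\]
Given a finite set $F\subseteq G$ and $\delta>0$, we call $\mathbf t$ \emph{$(F,\delta)$-sparse} if
\[
e_{\mathbf t}(UF)\le(1+\delta)(\abs U-1)\quad\text{for every non-empty finite }U\subseteq G.
\]
Inside $G*\FF_r$, the basis $z_1,\dots,z_r$ of $\FF_r$ satisfies this inequality with $\delta=0$, because the cosets of $G$ form a tree.

\begin{alphthm}\label{thm:sparse}
Let $G$ be a non-trivial countable group, let $r\geq 1$, and let $\pi_n\colon G*\FF_r\to G$ be retractions. Then $(\pi_n)$ converges completely if and only if, for every finite $F\subseteq G$ and every $\delta>0$, the tuple $(\pi_n(z_1),\dots,\pi_n(z_r))$ is $(F,\delta)$-sparse for all large $n$.
\end{alphthm}

\subsection*{Idea of the proof and plan of the paper}
Suppose for simplicity that $\Phi=\{\id\}$. We take $t$ to be the endpoint of a long random walk whose steps have large image under $q$. Then $q(t)$ is a long vector, spread out along the trajectory, and non-amenability makes any finite family of its translates almost orthogonal on average. If $x$ and $xt$ both lie in $UF$, then $\lambda(x)q(t)$ is at bounded distance from $q(u')-q(u)$ for some $u,u'\in U$. These differences span a space of dimension at most $\abs U-1$, so counting dimensions shows that $t$ is sparse. Sparsity lets us orient almost all edges $(x,xt)$ as if they pointed away from the root of a tree. Such an orientation gives a Haagerup inequality, and hence convergence of norms.

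Section~\ref{sec:prelim} contains basic facts on quasi-cocycles and random walks. Theorem~\ref{thm:sparse} is proved in Section~\ref{sec:sparse}, Theorem~\ref{thm:main} in Section~\ref{sec:main}, and the corollaries in Section~\ref{sec:cor}. We close with two questions.

\section{Preliminaries}\label{sec:prelim}
\subsection{Norms}
We compute norms in the right regular representation $(\rho(g)\xi)(x)=\xi(xg)$, which is unitarily equivalent to $\lambda$. If $B$ acts faithfully on $\mathcal H$, then $p=\sum c_w\otimes w$ acts on $\mathcal H\otimes\ell^2(H)$ by the matrix whose $(u,v)$ entry is $c_{u^{-1}v}$.

\begin{lemma}\label{lem:upper}
Let $G$ be non-trivial, let $H=G*\FF_r$ with $r\ge1$, and let $\pi_n\colon H\to G$ be homomorphisms. If $\limsup_n\norm{\pi_n(p)}\le\norm p$ for all $B$ and all $p\in B[H]$, then $(\pi_n)$ converges completely.
\end{lemma}
\begin{proof}
Along any free ultrafilter, $p\mapsto\lim\norm{\pi_n(p)}$ extends to a non-zero $C^*$-seminorm on $C^*_r(H)$. This algebra is simple \cite{PS}, so the seminorm is the norm. Thus $(\pi_n)$ converges strongly, and is eventually injective on each finite set. Pushing finitely supported vectors forward by $\pi_n$ now gives $\liminf_n\norm{\pi_n(p)}\ge\norm p$ for $p\in B[H]$.
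\end{proof}

\subsection{Quasi-cocycles}
We call a pair of countable groups $G\le\Gamma$ \emph{admissible} if $G$ is non-amenable and $\{g^{-1}ag\mid g\in G\}$ is infinite for every $a\in\Gamma\smallsetminus\{1\}$. For such a pair, $\lambda$ and $\rho$ denote the regular representations of $\Gamma$, and quasi-cocycles $G\to\ell^2(\Gamma)$ are defined as before.

\begin{lemma}\label{lem:admissible}
Let $G\in\Dreg$ have no non-trivial finite normal subgroups. Then $G\cong\Inn(G)$, and $G\le\Gamma$ is admissible for every countable $\Gamma$ with $G\le\Gamma\le\Aut(G)$.
\end{lemma}
\begin{proof}
A group in $\Dreg$ has no infinite amenable normal subgroup \cite[Theorem 3.4]{Thom}. The elements with finite conjugacy class form an amenable normal subgroup of $G$, which is therefore trivial. Hence every finite index subgroup of $G$ has trivial centralizer in $G$. If $\phi\in\Gamma$ has finitely many $G$-conjugates, then it fixes pointwise a normal subgroup $N$ of finite index in $G$. For $g\in G$ the element $g^{-1}\phi(g)$ then centralizes $N$, so $\phi=\id$.
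\end{proof}

\begin{lemma}\label{lem:large}
If $q_1,\dots,q_r\colon G\to\ell^2(\Gamma)$ are unbounded quasi-cocycles, then $\min_i\norm{q_i}$ is unbounded on $G$.
\end{lemma}
\begin{proof}
Let $D=\max_iD(q_i)$ and fix $M>0$. Choose $g$ with $\norm{q_r(g)}\ge2M+D$. By induction on $r$, choose $h$ with $\norm{q_i(h)}\ge M+D+\norm{q_i(g)}$ for all $i<r$. Then $\min_i\norm{q_i}\ge M$ at $h$ or at $hg$.
\end{proof}

\subsection{Random walks}\label{sec:walks}
Let $G\le\Gamma$ be admissible, and let $\mu$ be a probability measure with support $G$ and $\norm{\lambda(\mu)}\le\kappa<1$. Let $s_1,s_2,\dots$ be independent with law $\mu$, and put $X_0=1$ and $X_n=s_1\cdots s_n$.

\begin{lemma}\label{lem:walk}
Let $a,a'\in\Gamma$. Then:
\begin{itemize}
\item[(i)] $\PP(X_n=a)\le\kappa^n$;
\item[(ii)] if $a\ne1$, then $\PP(X_n^{-1}aX_n=a')\to0$;
\item[(iii)] $\PP(X_naX_n=a')\to0$;
\item[(iv)] the operators $A_L=\sum_{j=1}^L\rho(X_j)$ satisfy $\EE\norm{A_L}^2=o(L^2)$.
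\end{itemize}
\end{lemma}
\begin{proof}
The probability in (i) is a matrix entry of $\lambda(\mu)^n$. In (ii), $X_n^{-1}aX_n$ is an irreducible Markov chain on an infinite set, and counting measure is invariant. Such a chain is not positive recurrent, so its $n$-step transition probabilities tend to zero.

For (iii), let $E=\{x\in G\mid xax=a'\}$. If $xu,xv\in E$, then $uaxu=vaxv$, that is,
\[
x^{-1}(a^{-1}v^{-1}ua)x=vu^{-1}.
\]
By (ii), $\PP(X_nu\in E\text{ and }X_nv\in E)\to0$ whenever $u\ne v$. Hence $\limsup_n\sum_{u\in T}\PP(X_nu\in E)\le1$ for every finite $T\subseteq G$. Conditioning on the last $k$ steps and using (i), we get
\[
\limsup_n\PP(X_{n+k}\in E)\le\kappa^k+\PP(X_k\notin T).
\]
Let $T$ exhaust $G$, and then let $k\to\infty$.

For (iv), fix $\ell$ and write $A_{n\ell}=\sum_{i=0}^{n-1}\rho(X_{i\ell})A^{(i)}$, where the $A^{(i)}$ are independent copies of $A_\ell$. By Cauchy--Schwarz, $\norm{A_{n\ell}}^2\le n\norm{\sum_iA^{(i)*}A^{(i)}}$. The strong law of large numbers in a separable Banach space gives, almost surely,
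\[
\limsup_L\frac{\norm{A_L}^2}{L^2}\le\frac{\norm{\EE A_\ell^*A_\ell}}{\ell^2}\le\frac1{\ell^2}\sum_{j,k=1}^\ell\kappa^{\abs{j-k}}\le\frac{2}{(1-\kappa)\ell}.
\]
Since $\ell$ is arbitrary and $\norm{A_L}\le L$, the claim follows by dominated convergence.
\end{proof}

\section{Proof of Theorem~\ref{thm:sparse}}\label{sec:sparse}
Let $H=G*\FF_r$ and $Z=\{z_1^{\pm1},\dots,z_r^{\pm1}\}$. Each $w\in H$ has a unique \emph{normal form}
\[
w=a_0y_1a_1\cdots y_ma_m,\qquad a_j\in G,\ y_j\in Z,
\]
in which $a_j\ne1$ whenever $y_{j+1}=y_j^{-1}$. We call $m$ the \emph{length} of $w$ and the $a_j$ its \emph{constants}.

Fix a retraction $\pi\colon H\to G$ and put $\mathbf t=(\pi(z_i))_i$. An \emph{end} is a pair $(x,y)\in G\times Z$, and $x$ is its \emph{position}. An \emph{edge} is a pair of ends of the form $\{(x,y),(x\pi(y),y^{-1})\}$. Thus $e_{\mathbf t}(A)$ counts the edges with both positions in $A$. Given a finite symmetric set $F\subseteq G$ containing $1$, two distinct ends \emph{conflict} if their positions $x,x'$ satisfy $x^{-1}x'\in F$. A \emph{selection} is a set of ends that contains no conflicting pair and at most one end of each edge. It \emph{covers} an edge if it contains one of its ends.

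Cascioli \cite{Cascioli} constructs selections for free Burnside groups by deleting leaves and vertices of degree two. The next lemma is a randomized form of that procedure.

\begin{lemma}\label{lem:select}
Let $N\ge2$ be an integer and suppose that $\mathbf t$ is $(F^4,\frac1{3N})$-sparse. For every finite set $S$ of edges there is a random selection, made of ends of edges in $S$, that covers each edge of $S$ with probability at least $1-1/N$.
\end{lemma}
\begin{proof}
We use induction on $\abs S$, the empty case being trivial. Consider the conflict graph on the $2\abs S$ ends. If some end is isolated, we select it and apply induction to the other edges. So assume that no end is isolated.

We partition the ends into classes. Each component of size two is a class. In a larger component, choose a maximal set of centres at mutual distance at least $5$, and assign every end to a nearest centre. The class of a centre contains its ball of radius $2$, so it has at least three elements, and it lies in its ball of radius $4$. Therefore the positions in any class lie in a set of the form $uF^4$.

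Let $\mathcal G$ be the multigraph whose vertices are the classes and whose edge set is $S$. Put $\delta=\frac1{3N}$. By sparsity, any $k\ge1$ vertices of $\mathcal G$ span at most $(1+\delta)(k-1)$ edges. We claim that there are distinct edges $e_1,\dots,e_N$ forming a path whose $N-1$ interior vertices have degree two.

If a component of $\mathcal G$ is a cycle of length $k$, then $k\le(1+\delta)(k-1)$, so $k>N$ and the claim holds. Otherwise the vertices of degree at least three cut $S$ into paths with interior vertices of degree two. Let $V\le\abs S$ be the number of vertices of $\mathcal G$. The number of these paths is
\[
\frac12\sum_{\deg v\ge3}\deg v\le\frac32\sum_v(\deg v-2)=3(\abs S-V)\le3\delta V\le\frac{\abs S}N.
\]
One of them has at least $N$ edges, which proves the claim.

Choose $i\in\{1,\dots,N\}$ uniformly at random. For each $j\ne i$, select the end of $e_j$ that faces $e_i$ along the path. This selects exactly one end at each interior vertex. These vertices are whole components of the conflict graph, so the selected ends conflict neither with each other nor with ends of edges outside the path. Now apply induction to $S\smallsetminus\{e_1,\dots,e_N\}$.
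\end{proof}

The following estimate uses the decomposition into creation and annihilation operators from \cite{Haagerup,Buchholz,RX}.

\begin{lemma}\label{lem:haagerup}
Let $A\subseteq G$ be finite and symmetric with $1\in A$, and put $F=A^2$. Let $p=\sum c_w\otimes w\in B[H]$ be supported on elements of length at most $d$ with constants in $A$. If $\mathbf t$ is $(F^4,\frac1{3N})$-sparse for an integer $N\geq2$, then
\[
\norm{\pi(p)}\le(d+1)(d+2)\norm p+\frac dN\sum_w\norm{c_w}.
\]
\end{lemma}
\begin{proof}
Fix a selection $\Omega$. Reading a normal form $w=a_0y_1\cdots y_ma_m$ from $x\in G$, we traverse $m$ edges. The $j$-th one has \emph{initial} end $(x\pi(a_0y_1\cdots a_{j-1}),y_j)$, and we call its other end \emph{terminal}. Let $\chi_w$ be the indicator function of those $x$ for which all these edges are covered.

Let $\mathcal A_k$ be the set of normal forms $a_0y_1\cdots a_{k-1}y_k$ with constants in $A$, where $\mathcal A_0=\{1\}$. For $\alpha\in\mathcal A_k$, let $Q_\alpha$ be the indicator function of those $x$ for which all initial ends met when reading $\alpha$ from $x$ lie in $\Omega$. We regard these functions as multiplication operators. If $\alpha\ne\beta$ in $\mathcal A_k$, then at the first place where they differ the two initial ends conflict, so $Q_\alpha Q_\beta=0$. Hence the row
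\[
R_k=\bigl(1\otimes Q_\alpha\rho(\pi(\alpha))\bigr)_{\alpha\in\mathcal A_k}
\]
is a contraction.

Let $w$ be in the support of $p$. Since $w$ is in normal form, the terminal end of its $j$-th edge and the initial end of its $(j+1)$-st edge are distinct, and so they conflict. Thus $\chi_w(x)=1$ exactly when, for a necessarily unique $k$, the first $k$ edges have their initial ends selected and the others have their terminal ends selected. Write $w=\alpha_ka_k\beta_k^{-1}$ with $\alpha_k\in\mathcal A_k$ and $\beta_k\in\mathcal A_{m-k}$. We obtain
\[
\chi_w\rho(\pi(w))=\sum_{k=0}^mQ_{\alpha_k}\rho(\pi(w))Q_{\beta_k}.
\]
Summing over $w$ gives
\[
T_\Omega\coloneqq\sum_wc_w\otimes\chi_w\rho(\pi(w))=\sum_{k+l\le d}R_kM_{k,l}R_l^*.
\]
Here $M_{k,l}$ is the $\mathcal A_k\times\mathcal A_l$ matrix with $(\alpha,\beta)$ entry $\sum_ac_{\alpha a\beta^{-1}}\otimes\rho(a)$, summed over those $a\in G$ for which $\alpha a\beta^{-1}$ is a normal form as written.

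Let $M'_{k,l}$ be the same matrix with the sums taken over all $a\in G$. It is the submatrix of $p$ with rows in $\bigsqcup_\alpha G\alpha^{-1}$ and columns in $\bigsqcup_\beta G\beta^{-1}$, so $\norm{M'_{k,l}}\le\norm p$. The $(\alpha,\beta)$ entry of $M'_{k,l}-M_{k,l}$ is $c_{\alpha\beta^{-1}}\otimes1$ if $\alpha$ and $\beta$ end in the same letter of $Z$, and is zero otherwise. This matrix is block diagonal with respect to the last letter. Each block is a submatrix of $p$, with rows $\alpha^{-1}$ and columns $\beta^{-1}$, tensored with $1$. Therefore $\norm{M_{k,l}}\le2\norm p$, and
\begin{equation}\label{eq:T}
\norm{T_\Omega}\le(d+1)(d+2)\norm p.
\end{equation}

Now let $\xi,\eta\in\ell^2(G;\mathcal H)$ be unit vectors, with $\eta$ finitely supported. Apply Lemma~\ref{lem:select} to the edges traversed when reading an element of the support of $p$ from a point of the support of $\eta$. Then $\EE\chi_w\ge1-d/N$ on the support of $\eta$, so
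\[
\abs{\ip{\pi(p)\xi,\eta}-\EE\ip{T_\Omega\xi,\eta}}\le\frac dN\sum_w\norm{c_w}.
\]
Together with \eqref{eq:T}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Assume the sparsity condition, and let $p\in B[H]$ be supported on elements of length at most $d$. Lemma~\ref{lem:haagerup}, applied to $(p^*p)^k$ with $N$ arbitrarily large, gives
\[
\limsup_n\norm{\pi_n(p)}^{2k}\le(2kd+2)^2\norm p^{2k}.
\]
Take $2k$-th roots, let $k\to\infty$ and apply Lemma~\ref{lem:upper}.

Conversely, suppose that $(\pi_n)$ converges completely but that, after passing to a subsequence, no $\pi_n$ gives an $(F,\delta)$-sparse tuple. For each $n$, let $U$ be a set violating the inequality, and choose $u(x)\in U$ with $x\in u(x)F$ for each $x\in UF$. Each edge $\{(x,y),(x',y^{-1})\}$ with $x,x'\in UF$ joins $u(x)$ to $u(x')$. This defines a multigraph on $U$. In the direction from $u(x)$ to $u(x')$, we label the edge by
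\[
\omega=(u(x)^{-1}x)\,y\,(u(x')^{-1}x')^{-1}\in FZF^{-1},
\]
so that $u(x)\pi_n(\omega)=u(x')$. An oriented edge is determined by its label together with its initial vertex, or together with its terminal vertex. A non-backtracking path with $m$ edges spells a normal form of length $m$. By eventual faithfulness, the girth of the multigraph tends to infinity with $n$.

Put $k=\lceil1/\delta\rceil$ and discard the finitely many $n$ for which the girth is at most $k+1$. Among the subgraphs with $V\ge1$ vertices and more than $(1+\delta)(V-1)$ edges, choose one, $\mathcal G_n$, with $V$ minimal. It contains a cycle, so $V>k+1$. It has no vertex of degree at most one and no path of $k$ vertices of degree two, since deleting either would preserve the inequality. Let $V_n$ be its vertex set, let $E_{u,u'}$ denote the matrix units, and put
\[
p_n=\sum_{u\xrightarrow{\ \omega\ }u'}(\deg u\cdot\deg u')^{-1/2}E_{u,u'}\otimes\omega\ \in M_{V_n}(\mathbb C)[H],
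\]
summed over the oriented edges of $\mathcal G_n$. Then $p_n$ and $\pi_n(p_n)$ are the normalized adjacency operators of covers of $\mathcal G_n$ with vertex sets $V_n\times H$ and $V_n\times G$. In the second cover, the finite set $\{(u,u)\mid u\in V_n\}$ is a union of components, so $\norm{\pi_n(p_n)}=1$.

The first cover is a forest with no leaves and no path of $k$ vertices of degree two. If $X$ is a finite connected set in it and $b=\sum_{v\in X}(\deg v-2)$, then $b+2$ edges leave $X$, while $\abs X\le b+k(3b+1)$. So its edge Cheeger constant, normalized by degrees, is at least $1/(9k)$. By Cheeger's inequality \cite[Chapter 6]{LP}, $\norm{p_n}\le1-c$ for some $c=c(k)>0$.

The $p_n$ are supported in $FZF^{-1}$ and their coefficients are contractions. They therefore form one element $p\in B[H]$, where $B=\prod_nM_{V_n}(\mathbb C)$. We have $\norm p\le1-c$ and $\norm{\pi_n(p)}\ge1$ for all $n$, a contradiction.
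\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
We first show that the translates of a random trajectory overlap little on average. The setting is that of Section~\ref{sec:walks}.

\begin{lemma}\label{lem:overlap}
Let $W\subseteq\Gamma$ be finite, and put
\begin{gather*}
m_L(g)=\#\{(j,b,k)\mid1\le j,k\le L,\ b\in W,\ X_jbX_k^{-1}=g\},\\
\Theta_L=\sup_S\frac1{\abs S}\sum_{x,y\in S,\ x\ne y}m_L(x^{-1}y)^2,
\end{gather*}
where $S$ ranges over the non-empty finite subsets of $\Gamma$. Then $\EE\,\Theta_L=o(L^2)$.
\end{lemma}
\begin{proof}
The number $m_L(g)^2$ counts pairs of triples $(j,b,k)$, $(j',b',k')$ that both represent $g$. Fix $K\in\mathbb N$. Call a pair of triples \emph{near} if $\abs{j-j'}\le K$ and $\abs{k-k'}\le K$, and \emph{far} otherwise. At most $(2K+1)^2m_L(g)$ near pairs represent $g$. Moreover,
\[
\sum_{x,y\in S}m_L(x^{-1}y)=\sum_{b\in W}\ip{A_L\rho(b)A_L^*1_S,1_S}\le\abs W\norm{A_L}^2\abs S.
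\]
Hence $\Theta_L\le(2K+1)^2\abs W\norm{A_L}^2+N_{L,K}$, where $N_{L,K}$ counts the far pairs with
\begin{equation}\label{eq:coincide}
X_jbX_k^{-1}=X_{j'}b'X_{k'}^{-1}\ne1.
\end{equation}
By Lemma~\ref{lem:walk}(iv), it suffices to show that $\limsup_LL^{-2}\,\EE N_{L,K}\to0$ as $K\to\infty$.

Let $I$ and $J$ be the integer intervals indexing the steps that occur in $X_j^{-1}X_{j'}$ and in $X_k^{-1}X_{k'}$, and put $d=\abs{I\triangle J}$. There are at most $3(2d+1)^2L^2$ quadruples $(j,j',k,k')$ with a given $d$. Indeed, if $I\cap J=\emptyset$, then $\abs{j-j'}+\abs{k-k'}=d$. Otherwise, the endpoints of $J$ are within $d$ of those of $I$.

Equation \eqref{eq:coincide} implies $b\,X_k^{-1}X_{k'}=X_j^{-1}X_{j'}\,b'$. One of $I\smallsetminus J$ and $J\smallsetminus I$ contains an interval of length at least $d/2$. Given all other steps, this equation determines the product of the steps in that interval. By Lemma~\ref{lem:walk}(i), its probability is at most $\kappa^{d/2}$. So the pairs with $d>K$ contribute at most
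\begin{equation}\label{eq:tail}
3\abs W^2L^2\sum_{d>K}(2d+1)^2\kappa^{d/2}
\end{equation}
to $\EE N_{L,K}$.

Now consider a far pair with $d\le K$. Then $I\cap J$ is a non-empty interval $(i_0,i_1]$. Put $n=i_1-i_0$ and $Y=X_{i_0}^{-1}X_{i_1}$. Exchanging the two triples if necessary, assume $j<j'$. If $k<k'$, set
\[
a=(X_{i_0}^{-1}X_j)\,b\,(X_k^{-1}X_{i_0}),\qquad a'=(X_{i_1}^{-1}X_{j'})\,b'\,(X_{k'}^{-1}X_{i_1}).
\]
Then \eqref{eq:coincide} says that $a\ne1$ and $Y^{-1}aY=a'$. If $k>k'$, set
\[
a=(X_{i_0}^{-1}X_j)\,b\,(X_k^{-1}X_{i_1}),\qquad a'=(X_{i_1}^{-1}X_{j'})\,b'\,(X_{k'}^{-1}X_{i_0}).
\]
Then \eqref{eq:coincide} implies $Ya'Y=a$. In both cases $(a,a')$ involves only the steps in $I\triangle J$. It is thus independent of $Y$, and its law belongs to a finite list that does not depend on $n$ or $L$. Since $Y$ has the law of $X_n$, parts (ii) and (iii) of Lemma~\ref{lem:walk} and dominated convergence bound the probability of \eqref{eq:coincide} by some $\varepsilon_K(n)$ that tends to $0$ as $n\to\infty$.

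For fixed $K$ there are $O(L^2)$ far pairs with $d\le K$, and only $O(L)$ of them have any given value of $n$. They therefore contribute $o(L^2)$ to $\EE N_{L,K}$. Together with \eqref{eq:tail}, this completes the proof.
\end{proof}

The next proposition supplies the almost orthogonal vectors for the dimension count.

\begin{proposition}\label{prop:vectors}
Let $G\le\Gamma$ be admissible, let $q_1,\dots,q_r\colon G\to\ell^2(\Gamma)$ be unbounded quasi-cocycles, and let $\varepsilon>0$. There are $t\in G$ and $v_1,\dots,v_r\in\ell^2(\Gamma)$ such that:
\begin{itemize}
\item[(a)] $\norm{v_i}\ge1/\varepsilon$ and $\norm{q_i(t)-v_i}\le\varepsilon\norm{v_i}$ for all $i$;
\item[(b)] for every finite $S\subseteq\Gamma$ and every map $i\colon S\to\{1,\dots,r\}$, the unit vectors $f_x=\lambda(x)v_{i(x)}/\norm{v_{i(x)}}$ satisfy
\[
\sum_{x,y\in S,\ x\ne y}\abs{\ip{f_x,f_y}}^2\le\varepsilon\abs S.
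\]
\end{itemize}
\end{proposition}
\begin{proof}
Put $\kappa=1/(100r)$. By Kesten's criterion, $G$ carries a finitely supported probability measure of norm at most $\kappa/2$ in the regular representation. Mixing it with a rapidly decaying measure of full support, we obtain a probability measure $\nu$ with support $G$ such that $\norm{\lambda(\nu)}\le\kappa$ and
\[
c\coloneqq1+\max_iD(q_i)+\max_i\Bigl(\sum_u\nu(u)\norm{q_i(u)}^2\Bigr)^{1/2}<\infty.
\]
By Lemma~\ref{lem:large}, choose $h\in G$ with $\norm{q_i(h)}\ge1+400rc/\varepsilon$ for all $i$. We use the random walk with steps $s_j=u_jh$, where the $u_j$ are independent with law $\nu$. Its step law $\mu$ has support $G$, and $\norm{\lambda(\mu)}\le\kappa$.

\emph{Step 1: approximating $q_i(X_L)$.} Fix $i$, and put
\[
\xi_i=\lambda(h)^{-1}q_i(h),\qquad\Delta_n=q_i(X_n)-\sum_{j=1}^n\lambda(X_j)\xi_i,\qquad e_n=(\EE\norm{\Delta_n}^2)^{1/2}.
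\]
The vector $\Delta_1=q_i(u_1h)-\lambda(u_1)q_i(h)$ is within $D(q_i)$ of $q_i(u_1)$, so $e_1\le c$. Let $\Delta'_n$ be the copy of $\Delta_n$ formed from $s_{m+1},\dots,s_{m+n}$. Then
\begin{equation}\label{eq:split}
\norm{\Delta_{m+n}-\Delta_m-\lambda(X_m)\Delta'_n}\le c.
\end{equation}
Taking $m=1$ gives $\norm{\EE\Delta_{n+1}}\le2c+\kappa\norm{\EE\Delta_n}$, so $\norm{\EE\Delta_n}\le3c$ for all $n$. Taking $n=1$ and applying $\lambda(X_{m+1})^{-1}$ gives $\norm{\EE\lambda(X_m)^{-1}\Delta_m}\le3c$ in the same way. For $m=n$, independence now yields
\[
\EE\norm{\Delta_n+\lambda(X_n)\Delta'_n}^2=2e_n^2+2\operatorname{Re}\ip{\EE\lambda(X_n)^{-1}\Delta_n,\EE\Delta_n}\le2e_n^2+18c^2.
\]
By \eqref{eq:split}, $e_{2n}\le\sqrt2\,e_n+6c$. Hence $e_L\le16c\sqrt L$ whenever $L$ is a power of two. From now on $L$ is such a power.

\emph{Step 2: proof of (a).} For $w\in\ell^2(\Gamma)$ and $k\ge1$ we have
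\[
\EE\abs{\ip{w,\lambda(X_k)w}}\le\ip{\abs w,\lambda(\mu)^k\abs w}\le\kappa^k\norm w^2.
\]
It follows that
\begin{equation}\label{eq:second}
\EE\,\Bigl\lvert\,\Bigl\lVert\sum_{j=1}^L\lambda(X_j)w\Bigr\rVert^2-L\norm w^2\Bigr\rvert\le3\kappa L\norm w^2.
\end{equation}
Choose finitely supported vectors $w_i$ with $\norm{w_i-\xi_i}\le1$, so that $\norm{w_i}\ge400rc/\varepsilon$. Put
\[
t=X_L,\qquad v_i=\sum_{j=1}^L\lambda(X_j)w_i.
\]
Step 1 and \eqref{eq:second}, applied to $w_i-\xi_i$, give $\EE\norm{q_i(t)-v_i}\le18c\sqrt L$. By Markov's inequality and \eqref{eq:second}, the inequalities
\begin{equation}\label{eq:good}
\norm{q_i(t)-v_i}\le180rc\sqrt L,\qquad\norm{v_i}^2\ge\tfrac12L\norm{w_i}^2\qquad(1\le i\le r)
\end{equation}
hold simultaneously with probability at least $1-\frac1{10}-6r\kappa>\frac12$. They imply (a).

\emph{Step 3: proof of (b).} Let $P$ be the union of the supports of the $w_i$, and let $W=PP^{-1}$. This set does not depend on $L$. We have
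\[
\abs{\ip{\lambda(x)v_i,\lambda(y)v_l}}\le\sum_{j,k}\abs{\ip{w_i,\lambda(X_j^{-1}x^{-1}yX_k)w_l}}\le\norm{w_i}\norm{w_l}\,m_L(x^{-1}y).
\]
So, when \eqref{eq:good} holds, the sum in (b) is at most $4L^{-2}\Theta_L\abs S$. By Lemma~\ref{lem:overlap}, for large $L$ we have $4L^{-2}\Theta_L\le\varepsilon$ with probability greater than $\frac12$. Some outcome therefore satisfies both (a) and (b).
\end{proof}

\begin{thm}\label{thm:tuples}
Let $G\in\Dreg$ have no non-trivial finite normal subgroups, and let $\phi_1,\dots,\phi_r\in\Aut(G)$ be distinct in $\Out(G)$. For every finite $F\subseteq G$ and every $\delta>0$ there is $t\in G$ such that $(\phi_1(t),\dots,\phi_r(t))$ is $(F,\delta)$-sparse.
\end{thm}
\begin{proof}
Let $\Gamma\le\Aut(G)$ be generated by $G$ and the $\phi_i$, so that $\phi_i(g)=\phi_ig\phi_i^{-1}$ in $\Gamma$. The pair $G\le\Gamma$ is admissible by Lemma~\ref{lem:admissible}. Let $q\colon G\to\ell^2(G)\subseteq\ell^2(\Gamma)$ be an unbounded quasi-cocycle. Then
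\[
q_i(g)=\lambda(\phi_i)^{-1}q(\phi_i(g))
\]
defines unbounded quasi-cocycles $G\to\ell^2(\Gamma)$. We may assume $1\in F$. Put $C=D(q)+\max_{a\in F}\norm{q(a)}$, and choose $\varepsilon>0$ so small that
\[
\theta\coloneqq1-(3C+1)^2\varepsilon^2>0\quad\text{and}\quad\frac{1+\varepsilon}{\theta^2}\le1+\delta.
\]
Let $t$ and $v_1,\dots,v_r$ be given by Proposition~\ref{prop:vectors}, and let $\mathbf t=(\phi_i(t))_i$.

Let $U\subseteq G$ be finite and non-empty, and put
\[
S=\{x\phi_i\mid x\in UF,\ x\phi_i(t)\in UF\}\subseteq\Gamma.
\]
The cosets $G\phi_i$ are distinct, so $x\phi_i$ determines $(x,i)$ and $\abs S=e_{\mathbf t}(UF)$. For $s=x\phi_i\in S$ let $f_s=\lambda(s)v_i/\norm{v_i}$. Let $\Pi$ be the orthogonal projection onto the span of the vectors $q(u')-q(u)$ with $u,u'\in U$. Its rank is at most $\abs U-1$.

If $x\in uF$ and $x\phi_i(t)\in u'F$, then $\lambda(s)q_i(t)=\lambda(x)q(\phi_i(t))$ is within $3C$ of $q(u')-q(u)$. By (a), the unit vector $f_s$ is within $(3C+1)\varepsilon$ of the range of $\Pi$, so $\norm{\Pi f_s}^2\ge\theta$. Let $T$ be the sum of the rank one projections onto the $f_s$, $s\in S$. By (b), $\Tr(T^2)=\sum_{s,s'}\abs{\ip{f_s,f_{s'}}}^2\le(1+\varepsilon)\abs S$. Cauchy--Schwarz now gives
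\[
\theta^2\abs S^2\le\Tr(\Pi T)^2\le\Tr(\Pi)\Tr(T^2)\le(\abs U-1)(1+\varepsilon)\abs S.
\]
Thus $e_{\mathbf t}(UF)\le(1+\delta)(\abs U-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We saw in the introduction that (iii) implies (ii). If two distinct elements $\phi,\psi\in\Phi$ satisfy $\phi(x)=g\psi(x)g^{-1}$ for all $x$, then every $\pi_t$ kills $z_\phi^{-1}gz_\psi g^{-1}\ne1$. So (ii) implies (i).

Assume (i). Write $G$ and $\Phi$ as increasing unions of non-empty finite sets $F_n$ and $\Phi_n$. By Theorem~\ref{thm:tuples}, choose $t_n$ such that $(\phi(t_n))_{\phi\in\Phi_n}$ is $(F_n,1/n)$-sparse. Sparsity passes to subtuples and to smaller sets $F$. By Theorem~\ref{thm:sparse}, the restrictions of $\pi_{t_n}$ to each $G*\FF(\Phi_k)$ converge completely. Every $p\in B[G*\FF(\Phi)]$ is supported in one of these subgroups, and has the same norm there. This proves (iii).
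\end{proof}

\section{Groups of automorphisms}\label{sec:cor}
Let $G$ be as in Theorem~\ref{thm:main}, and let $G\le\Lambda\le\Aut(G)$ with $Q=\Lambda/G$ countable. Choose a transversal $\Phi$ for $G$ in $\Lambda$, and let $(t_n)$ be given by Theorem~\ref{thm:main}(iii). Let $\sigma_n\colon\Lambda*\ip z\to\Lambda$ be the retraction with $\sigma_n(z)=t_n$.

The kernel $K$ of the map $\Lambda*\ip z\to Q$ that kills $z$ is generated by $G$ and the elements $\phi z\phi^{-1}$, $\phi\in\Phi$. So $z_\phi\mapsto\phi z\phi^{-1}$ defines a surjection $G*\FF(\Phi)\to K$, whose composition with $\sigma_n$ is $\pi_{t_n}$. By eventual faithfulness, this surjection is an isomorphism. Hence the restrictions $\sigma_n|_K\colon K\to G$ converge completely.

\begin{proof}[Proof of Corollary~\ref{cor:mif}]
A word $w\ne1$ has finitely many constants, so we may assume that $Q$ is countable. If $w\notin K$, then $\sigma_n(w)\notin G$. If $w\in K$, then $\sigma_n(w)\ne1$ for large $n$.
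\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
Let $p=\sum c_w\otimes w\in B[\Lambda*\ip z]$, let $E\subseteq Q$ be the image of its support, and let $\varepsilon>0$. Exactness of $Q$ is equivalent to Yu's property A \cite{OzawaA}. So there are a finite set $T\subseteq Q$ and non-negative unit vectors $\zeta_x\in\ell^2(xT)$, $x\in Q$, with $\ip{\zeta_x,\zeta_{xe}}\ge1-\varepsilon$ for all $e\in E$.

Define an isometry $J\colon\ell^2(\Lambda)\to\ell^2(\Lambda)\otimes\ell^2(Q)$ by $J\delta_g=\delta_g\otimes\zeta_{gG}$, and tensor it with the identity of $\mathcal H$. Then
\[
\norm{\sigma_n(p)-J^*(\sigma_n(p)\otimes1)J}\le\varepsilon\sum_w\norm{c_w}.
\]
Let $\Lambda_y\subseteq\Lambda$ be the preimage of $yT^{-1}$. The range of $J$ lies in $\bigoplus_{y\in Q}\ell^2(\Lambda_y)\otimes\delta_y$. Since $\sigma_n(p)$ commutes with left translations, its compressions to the sets $\Lambda_y$ all have the same norm. This norm bounds that of $J^*(\sigma_n(p)\otimes1)J$.

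Write $\Lambda_1=\bigsqcup_{\phi\in\Phi_0}G\phi$ with $\Phi_0\subseteq\Phi$ finite. The compression of $\sigma_n(p)$ to $\Lambda_1$ is $\sigma_n(p')$, where $p'\in M_{\Phi_0}(B)[K]$ has entries
\[
p'_{\phi,\psi}=\sum_{w:\ \phi w\psi^{-1}\in K}c_w\otimes\phi w\psi^{-1}.
\]
In the same way, $p'$ is the compression of $p$ to $\bigsqcup_{\phi\in\Phi_0}K\phi$. Hence $\norm{\sigma_n(p')}\to\norm{p'}\le\norm p$. As $\varepsilon$ is arbitrary, $\limsup_n\norm{\sigma_n(p)}\le\norm p$, and Lemma~\ref{lem:upper} applies.
\end{proof}

\section{Concluding thoughts}
Theorem~\ref{thm:tuples} controls finitely many automorphisms at a time. Exactness was used only to reduce a norm in $\Lambda$ to finitely many cosets of $G$, and we do not know whether it is needed.

\begin{problem}
Does Corollary~\ref{cor:exact} hold for every countable $\Lambda$ between $\Inn(G)$ and $\Aut(G)$?
\end{problem}

The dimension count in Theorem~\ref{thm:tuples} uses the values of $q$, and not only its coboundary. It therefore says nothing about classes in $H^2_b(G;\ell^2(G))$ that are non-zero in ordinary cohomology.

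\begin{problem}
Let $G$ be a countable group with no non-trivial finite normal subgroups and with $H^2_b(G;\ell^2(G))\ne0$. Can $G$ satisfy a mixed identity?
\end{problem}

\end{document}
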